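\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\En}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\vv}{\mathfrak v}
\newcommand{\ov}{\overline}
\newcommand{\ord}{\operatorname{ord}}

\title{The dynamical Bogomolov conjecture for curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We solve the dynamical Manin--Mumford and Bogomolov problems for curves, for every polarized endomorphism over a number field and in every dimension. A curve containing a small sequence of points is preperiodic, unless it comes from an elliptic curve in an abelian variety. In both cases it contains infinitely many preperiodic points.
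\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The proof of Bogomolov's conjecture by Ullmo \cite{Ul} and Zhang \cite{Zh98} has two ingredients: the equidistribution of small points, and the difference morphism of an abelian variety. The first one is now available in great generality, through the work of Yuan \cite{Yu} and, over adelic curves, of Chen and Moriwaki \cite{CM3}. In particular it applies to the canonical metrics of a polarized dynamical system. The second one has no dynamical counterpart.

Let us recall the problem. An endomorphism $f$ of a projective variety over $\Qb$ is \emph{polarized} if $f^*L\simeq L^{\otimes d}$ for an ample line bundle $L$ and some $d\geqslant2$. Its canonical height $\hat h_f$ vanishes exactly at the preperiodic points. A sequence of distinct points is \emph{small} if its heights tend to $0$. Zhang \cite{Zh95} conjectured that a subvariety with a generic small sequence is preperiodic. Ghioca, Tucker and Zhang \cite{GTZ} found that the diagonal in the square of an elliptic curve with complex multiplication can be an exception. Since then the question has been whether all exceptions come from abelian varieties.

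Apart from group varieties, the answer is known for products of rational maps of $\PP^1$, by Ghioca, Nguyen and Ye \cite{GNY}; see \cite{JY} for a uniform version. Dujardin, Favre and Ruggiero \cite{DFR} treated curves with infinitely many preperiodic points under regular polynomial maps of the plane, with a condition at infinity. Gauthier and Taflin \cite{GaT} obtained sparsity results for general maps and subvarieties of bounded degree. In this article we treat curves, with no assumption on the endomorphism or on the ambient variety.

\begin{theo}\label{main}
Let $f$ be a polarized endomorphism of a projective variety $X_0$ over $\Qb$, and let $Z\subseteq X_0$ be an irreducible curve containing a small sequence. Assume that $Z$ is not preperiodic. Then there are a normal projective variety $X'$ of dimension $k\geqslant2$, a finite morphism $p:X'\to X_0$, a lift $f':X'\to X'$ of an iterate of $f$, and a curve $Z'\subseteq X'$ with Zariski dense $f'$-orbit, such that $p(Z')$ is a forward image of $Z$ and the following hold.
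\begin{enumerate}
\item The map $f'$ is \'etale on a totally invariant Zariski open subset of $X'$, which is biholomorphic to the quotient of $\CC^k$ by a nilpotent group acting freely.
\item The Albanese map $\alpha:X'\dashrightarrow A$ is dominant and sends $Z'$ onto a torsion translate of an elliptic curve. On $Z'$, the function $\hat h_f\circ p$ is a positive multiple of the pull-back by $\alpha$ of a N\'eron--Tate height.
\end{enumerate}
\end{theo}

As an application, the Bogomolov and Manin--Mumford conditions are equivalent for curves, and Zhang's conjecture holds as first stated in large classes.

\begin{coro}\label{cor}
Let $f$ be a polarized endomorphism over $\Qb$ and $Z$ an irreducible curve containing a small sequence. Then $Z$ contains infinitely many preperiodic points. Moreover $Z$ is preperiodic in each of the following cases:
\begin{enumerate}
\item for one embedding $\Qb\subset\CC$, the iterates of $f$ form a normal family on a non-empty open subset of $Z(\CC)$;
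\item $f$ is an endomorphism of $\PP^q$ extending a polynomial map of $\mathbb A^q$, and $Z$ meets $\mathbb A^q$.
\end{enumerate}
\end{coro}

We do not treat subvarieties of higher dimension, nor the description of the exceptions by commuting endomorphisms proposed in \cite{GT}.

Here is the idea of the proof. Let $T$ be the Green current on the closure $X$ of the orbit of $Z$, and $k=\dim X$. Rescaling $f^m|_Z$ near a random point produces a stationary random entire curve, which we call a leaf. A leaf comes with a backward orbit, its past. The central step is to show that the leaf, or at least its tangent direction, is independent of its past. For this the equidistribution of the measures $T\wedge[f^m(Z)]$ is not enough, and we prove an equidistribution statement for the currents $[f^m(Z)]$ themselves. We embed $f^m(Z)$ in a complete intersection of small sections of comparable degree, and deduce that the current of the leaves is bounded by a multiple of $T^{k-1}$. There is one obstruction, which occurs for polynomial maps; in its presence a variational argument replaces the bound. Independence of the past then forces the iterates of $f$ to ramify like coverings of an orbifold, and the fundamental group of this orbifold has polynomial growth.

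Several ideas are borrowed. The leaves are built like the sceneries of Furstenberg and Hochman \cite{Ho}, with the mass transport principle of \cite{AL}. Formula \eqref{martingale} is the mechanism of Ledrappier's invariance principle \cite{Le}. Efficient complete intersections go back to Chardin and Philippon \cite{CP}. Lemma \ref{expansion} and its use follow Berteloot--Dupont \cite{BeD} and Dujardin \cite{Du}. The functions of \S\ref{sec:withpole} are the geodesic rays of \cite{RW}. The uniformization is modelled on the work of Dinh and Sibony on commuting maps \cite{DS}, and on the Franks--Gromov argument for expanding maps \cite{Gr}.

The second section constructs the leaves. The third contains the arithmetic of small sections, and the fourth proves independence of the past. In the fifth section we uniformize $X$, and in the sixth we prove Theorem \ref{main} and Corollary \ref{cor}. An appendix collects the facts of Arakelov geometry, pluripotential theory and ergodic theory that we use.

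\section{Limit leaves}

Until the end of the proof of Theorem \ref{main}, the curve $Z$ contains a small sequence and is not preperiodic. Replacing $f$ by an iterate and $Z$ by a forward image, and normalizing, we may assume that the orbit of $Z$ is Zariski dense in a normal irreducible variety $X$ of dimension $k\geqslant2$. By \cite[Corollary 2.2]{Fa} we may assume that $X\subseteq\PP^q$, that $L=\mathcal O(1)$, and that $f$ extends to $\PP^q$.

Everything is defined over a number field $K$. We fix an embedding $\Qb\subset\CC$ and call $\infty$ the corresponding place. Sums $\sum_v$ over places carry the weights of the product formula, scaled so that $\infty$ has weight $1$. Let $\ov L$ be $L$ with its canonical metric, $T$ its curvature at $\infty$, and $\mu=T^k/\deg X$. Write the Fubini--Study form as $\omega=T+dd^cu$, where $u$ is H\"older continuous and $\int u\,d\mu=0$. The letter $c$ denotes positive constants. We use the natural extension $(\hat X,\hat f,\hat\mu)$, the boxes and the unstable manifolds of \S\ref{app:dyn}.

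Let $C$ be the normalization of $Z$ and $\phi_m:C\to X$ the map induced by $f^m$. Put
\[Z_m=f^m(Z),\qquad D_m=d^m\deg Z,\qquad \mu_C=\phi_m^*T/D_m.\]
Zhang's inequality \cite{Zh95} gives $\ov L{}^2=0$ on $C$. By \cite{BGT}, there is a set $\cM\subseteq\mathbb N$ of density one such that a proper subvariety of $X$ over $\Qb$ contains only finitely many $Z_m$ with $m\in\cM$. Applying Yuan's theorem \cite{Yu} to small points of these curves, we get
\begin{equation}\label{equi}
(\phi_m)_*\mu_C\longrightarrow\mu\qquad(m\in\cM).
\end{equation}

\subsection{Construction of the leaves}

Let $\beta(t)=\max(0,1-|t|)$. For a measure $\tau$ on $\CC$ without atoms, define the radius $r_j(t)$ by
\[\int\beta\Big(\frac{s-t}{r_j(t)}\Big)\,d\tau(s)=d^{-j}.\]

\begin{defi}
A \emph{leaf} is a sequence $\Phi=(\Phi_n)_{n\in\mathbb Z}$ of entire curves in $X$ with $f\circ\Phi_n=\Phi_{n+1}$, such that $0$ lies in the support of $\tau=\Phi_0^*T$ and $r_0(0)=1$. We write $r_j=r_j(0)$. The \emph{root} of $\Phi$ is $\hat x=(\Phi_n(0))_n\in\hat X$. Its \emph{shift} is $F\Phi=(t\mapsto\Phi_{n+1}(r_1t))_n$.
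\end{defi}

The measure $\tau$ has infinite mass, by Lemma \ref{brody} applied to the curves $\Phi_{-n}$.

Identify an open subset of $C(\CC)$ of full $\mu_C$-measure with a bounded open set $O\subset\CC$, using finitely many relatively compact charts. Let $r_m(z)$ be the radii of $\phi_0^*T$ on $O$. The \emph{scenery} at $(m,z)$ is the sequence of maps $t\mapsto\phi_{m+n}(z+r_m(z)t)$. We choose $z$ at random according to $\mu_C$, and $m$ uniformly in $[1,m_0]$.

\begin{prop}\label{leaves}
Along a sequence $m_0\to\infty$, the sceneries converge in law, locally uniformly, to a random leaf. Its law $\bP$ has the following properties.
\begin{enumerate}
\item It is invariant under $F$, and the root has law $\hat\mu$.
\item If $h(\Phi;s,t)\geqslant0$ is unchanged by reparametrizations $t\mapsto at+b$ with $a>0$, then $\bE\int h(\Phi;0,t)\,d\tau(t)=\bE\int h(\Phi;t,0)\,d\tau(t)$.
\item Almost surely $r_{-n}\geqslant d^{n/3}$ for large $n$.
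\end{enumerate}
\end{prop}

\begin{proof}
Since $u$ is H\"older, $r_m(z)\geqslant e^{-cm}$. By telescoping,
\begin{equation}\label{tele}
\bE\log(r_{m-j}/r_{m+j})\leqslant cj.
\end{equation}
Put $\ell_z(r)=\int\beta((s-z)/r)\,\phi_0^*T(s)$ and let $R\geqslant1$. Cutting $\CC$ into squares of side $r/4$ shows that $Q=\ell_z(3Rr)/\ell_z(r)$ has $\mu_C$-integral at most $cR^2$. Suppose that $r_{m-j}\leqslant Rr_m$, and take the integer $i$ with $r=e^{-i}\leqslant r_m<er$. Then $Q\geqslant d^j$, at most $1+\log_dQ$ values of $m$ give the same $i$, and $|i|\leqslant cm_0$. Hence
\begin{equation}\label{doubling}
\bP(r_{m-j}\leqslant Rr_m)\leqslant cR^2jd^{-j}.
\end{equation}
So the mass of the scenery on any fixed disc is bounded in probability.

Suppose that this mass is less than $d^j$ on $\DD(3R)$, and at least $2d^{-j}$ on a disc $\Delta\subset\DD(R)$ of radius $\varepsilon$. Every point of $\Delta$ then has $r_{m-j}/r_{m+j}\geqslant R/4\varepsilon$. The roots $z$ for which a given point of $O$ lies in such a disc have $\phi_m^*T$-mass at most $d^j$, since they all lie in the disc $\DD(3R)$ of one of them of nearly maximal radius. By \eqref{tele}, this situation has probability tending to $0$ with $\varepsilon$. Thus no atoms appear in the limit, and the laws are tight by Lemma \ref{brody}.

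Property (1) follows from the averaging over $m$ and from \eqref{equi}. Property (2) is the limit of the symmetry of $\mu_C\otimes\phi_m^*T$. Property (3) follows from \eqref{doubling} and the Borel--Cantelli lemma.
\end{proof}

We call (2) \emph{mass transport}. An object attached to leaves is \emph{equivariant} if it does not depend on the parametrization. The \emph{mean} of an equivariant measure $\alpha$ on $\CC$ is
\begin{equation}\label{mean}
I(\alpha)=d^{-n}\,\bE\int\beta\big(t/r_{-n}(t)\big)\,d\alpha(t).
\end{equation}
By mass transport it does not depend on $n$, one has $I(\tau)=1$, and the two marginals of an equivariant measure on $\CC^2$ have the same mean. Composing $\alpha$ with $F$ multiplies its mean by $d$. If $\alpha$ is the limit of measures $\alpha_m$ on $C$, read on the sceneries, Fatou's lemma gives
\begin{equation}\label{fatou}
I(\alpha)\leqslant\liminf\bE\,\alpha_m(C)/D_m.
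\end{equation}
Since $\tau$ has infinite mass, mass transport also shows that \emph{an equivariant finite subset of $\CC$ is almost surely empty}.

A \emph{family} is the law $\bP$ conditioned on an equivariant $F$-invariant event. As $\hat\mu$ is ergodic, it again satisfies (1)--(3).

\subsection{Leaves in unstable manifolds}

\begin{prop}\label{poly}
Almost surely $t\mapsto(\Phi_n(t))_n$ embeds $\CC$ in the unstable manifold $W$ of the root. In the coordinates $\zeta$ of \S\ref{app:dyn}, based at any typical point $\hat x$ of $W$, it is polynomial of degree at most $c$.
\end{prop}

\begin{proof}
By recurrence, $\Phi_{-n}$ has derivative $O(1/r_{-n})$ on $\DD(r_{-n})$ for infinitely many $n$. The point $\Phi_{-n}(0)$ is exponentially close to $x_{-n}$. By Proposition \ref{leaves}(3), the disc $\DD(d^{n/4})$ is therefore mapped into $\Omega_n$, where $|\zeta|\leqslant e^{cn}$. So the map is polynomial of bounded degree. If it were not an embedding, its critical points, or failing that its double points, would form a non-empty equivariant finite set.
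\end{proof}

Let $P\subset W$ be the image curve. The conditional measures of $\hat\mu$ on unstable manifolds are $\mu_W=\pi_0^*\mu$. By mass transport, the conditional measure of the root on $P$ is $\tau$. Disintegrating in the sets $\hat f^n(B\times\Sigma)$, whose slices exhaust $W$, we obtain for almost every $W$ a measure $\nu_W$ on curves in $W$ with $\mu_W=\int\tau_P\,d\nu_W(P)$. For every box and every equivariant $\alpha$,
\begin{equation}\label{box}
I(1_{B\times\Sigma}\,\alpha)=\int_\Sigma\int\alpha_P(B\times\{w\})\,d\nu_W(P)\,d\kappa(w).
\end{equation}
We have $\hat f_*\nu_W=d^{1-k}\nu_{\hat fW}$. Since $I(\Phi_0^*\omega)\leqslant1$,
\[S_W=\int[P]\,d\nu_W(P)\]
is a closed positive current. We write $S_w$ for its restriction to $B\times\{w\}\simeq B$. The components of $P\cap(B\times\{w\})$ are called \emph{plaques}. The \emph{tangent measure} of $W$ is the $\nu_W$-integral of the area measures $\pi_0^*\omega|_P$, lifted to $\PP(TW)$ by the tangent lines. The same definitions apply to any family.

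\begin{prop}\label{transv}
\begin{enumerate}
\item Almost surely, for every proper subvariety $Y\subset X$ over $\Qb$, the curve $P$ meets $\pi_0^{-1}(Y)$ only at smooth points of codimension one, and transversally.
\item In a family in which $\Phi_0$ has a critical point, $\nu_W$ is locally carried by the leaves of countably many local holomorphic foliations. A given local analytic hypersurface contains almost none of them.
\end{enumerate}
\end{prop}

\begin{proof}
The curves of Proposition \ref{poly} form a countable union of complex manifolds. Write $\nu_W=\sum\nu_i$, where $\nu_i$ is carried by a connected locally closed complex submanifold $\mathcal V_i$ and vanishes on complex submanifolds of smaller dimension. As $\mu_W$ does not charge analytic sets, the evaluation map of the universal curve over $\mathcal V_i$ is somewhere a submersion. So for $\nu_i$-almost every $P$, the space $V=T_P\mathcal V_i$ of algebraic sections of the normal bundle of $P$ generates this bundle off a finite set.

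Off that set, the curves violating (1) lie in countably many submanifolds of smaller dimension, by Sard's theorem. So on a typical leaf (1) fails at finitely many points only, hence nowhere.

In case (2), $\Phi_0$ has infinitely many critical points $t$. By (1), near each of them $\pi_0$ has the form $(x,y)\mapsto(x^e,y)$, and $P$ crosses $\{x=0\}$ in the direction $\partial_x$. This analytic condition holds on a neighbourhood of almost every such $P$ in $\mathcal V_i$. So a section in $V$ which vanishes at $t$ vanishes there to second order. This property of $t$ is algebraic, hence holds for general $t$. Differentiating, we see that the space of sections vanishing at $t$ does not depend on $t$, so it is zero. Therefore $\dim\mathcal V_i=k-1$, and the evaluation map is generically \'etale.
\end{proof}

The irreducible germs of analytic curves in $X$ form a Riemann surface with uncountably many components, on which $f$ acts as a finite branched covering. Let $\Lambda_n$ be the component through which $\Phi_n$ factors, and $h_n:\CC\to\Lambda_n$ the induced map. By the \emph{germ} of the leaf at $t$ we mean $h_0(t)$.

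\subsection{Two forms of independence}

\begin{defi}
We say that \emph{germs are independent of the past} if, conditionally on some $F$-invariant event $\cA$ of positive probability, the germ at $0$ and the root $\hat x$ are independent given $x_0$.

We say that \emph{tangents are independent of the past} in a family if the following holds. Whenever open subsets of two typical unstable manifolds are mapped isomorphically by $\pi_0$ onto the same open set, their tangent measures correspond.
\end{defi}

Let $\xi$ be a datum at the root, such as the germ, with $\xi(F\Phi)=A_x\xi(\Phi)$, where $x=x_0$ and $A_x$ is injective. Let $m_{\hat x}$ and $m_x$ be its conditional laws given $\hat x$ and given $x$. Then $A_x^nm_{\hat x}$ and $A_x^nm_x$ are the conditional laws at $\hat f^n\hat x$, given the whole past and given its last $n$ steps. By stationarity and the martingale theorem,
\begin{equation}\label{martingale}
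\operatorname{dist}(A_x^nm_{\hat x},A_x^nm_x)\longrightarrow0\quad\text{in probability}.
\end{equation}
This holds for the Prokhorov distance, and also in total variation when $m_{\hat x}\ll m_x$.

\begin{lemm}\label{criterion}
Let $\alpha$ be a non-zero equivariant measure without atoms. Assume that:
\begin{enumerate}
\item[(a)] the images in $X$ of the measures $\int\alpha_P\,d\nu_W(P)$ are absolutely continuous with respect to one fixed finite measure;
\item[(b)] for $\alpha$-almost every $t$, the leaf carries a probability measure $\varpi_t$ without atoms whose image under $\Phi_0$ depends only on $\Phi_0(t)$.
\end{enumerate}
Then germs are independent of the past. The same holds if $\bP$ is a shift-invariant average of laws which satisfy mass transport, have root law $\hat\mu$, and each satisfy these assumptions.
\end{lemm}

\begin{proof}
Two leaves whose images share an uncountable set have the same $\Lambda_0$, and $\Lambda_0$ has only countably many multiple points. So by (b), the germ at $t$ is a function of $\Phi_0(t)$, $\alpha$-almost everywhere. Then the germ of $\Phi_{-n}$ is a function of $\Phi_{-n}(t)$.

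For large $n$, with positive probability, the root of $F^{-n}\Phi$ and a set of positive $\alpha$-measure lie in one plaque. By (a), there is thus a box in which, for a positive measure set of $w$, the measure on plaques of positive $\tau$-mass is not singular to one fixed measure. Averaging over $w$, we find that for $\xi$ the germ, $m_{\hat x}$ is not singular to $m_x$ with positive probability. This property survives an averaging of laws.

Let $\cA$ be the event carrying the part of $m_{\hat x}$ which is absolutely continuous with respect to $m_x$. It is invariant, because $A_xm_x\leqslant d^km_{f(x)}$. After conditioning on $\cA$ we have $m_{\hat x}\ll m_x$. The maps $A_x$ preserve total variation, so \eqref{martingale} gives $m_{\hat x}=m_x$.
\end{proof}

\begin{lemm}\label{ramified}
If tangents are independent of the past in a family in which $\Phi_0$ has a critical point, then germs are independent of the past.
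\end{lemm}

\begin{proof}
Fix two pasts $w,w'$ in a box and apply Proposition \ref{transv}(2). Two distinct foliations are tangent only along a proper analytic set, which has area zero on the plaques. So almost every tangent line determines its plaque, in the same way for $w$ and $w'$. The measures on plaques therefore agree.
\end{proof}

\section{Equidistribution of currents}

In this section we compare $S_W$ with $T^{k-1}$, and we describe the obstruction to this comparison. The integer $m$ tends to infinity in $\cM$.

\subsection{Small complete intersections}

Fix $q-k$ forms vanishing on $X$ such that the wedge product $J_0$ of their differentials is non-zero on $X$. Norms of forms are supremum norms on $\PP^q$ for the canonical metric.

\begin{lemm}\label{ci}
There are forms $s_1,\dots,s_{k-1}$ over $K$ vanishing on $Z_m$, of degrees $n_1\leqslant\dots\leqslant n_{k-1}$, with the following properties.
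\begin{enumerate}
\item $n_1\to\infty$ and $n_1\cdots n_{k-1}\leqslant c\deg Z_m$.
\item $J_i=J_0\wedge ds_1\wedge\dots\wedge ds_i$ does not vanish identically on $Z_m$.
\item At each place $v$ there are forms $s_{i,v}$ over $K_v$, vanishing on $Z_m$ and giving the same restrictions $J_i|_{Z_m}$, with $\sum_v\log\|s_{i,v}\|_v\leqslant o(n_i)$.
\end{enumerate}
\end{lemm}

\begin{proof}
By \cite[Theorem 1.3]{Wa}, in an affine chart $Z_m$ is a component of the zero set of polynomials $p_1,\dots,p_{q-1}$ with $\prod\deg p_i\leqslant c_0\deg Z_m$, where the integer $c_0$ depends only on $q$. Order them by degree. By B\'ezout's theorem, they generate an ideal of colength at most $c_0$ in the regular local ring $\mathcal O$ of $\PP^q$ at $Z_m$.

We construct regular parameters $t_i$ of $\mathcal O$ with $\deg t_i\leqslant c\deg p_i$. Given $t_1,\dots,t_{i-1}$, the ring $\mathcal O/(t_1,\dots,t_{i-1})$ has dimension $q-i$, and $p_{i+1},\dots,p_{q-1}$ cut out a subscheme of positive dimension. So one of $p_1,\dots,p_i$ has order at most $c_0$ in this ring. The minors of the Jacobian matrix of $t_1,\dots,t_{i-1}$ give derivations which generate those of the ring and raise degrees by $O(\deg p_i)$. Applying fewer than $c_0$ of them, we obtain a polynomial $t_i$ of order one.

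Keep $k-1$ of the $t_i$ whose differentials are independent on $X$ along $Z_m$. They can be taken over $K$. Renumber them by degree and put $n_i=2\deg t_i$. By \eqref{equi}, the curves $Z_m$ do not lie in hypersurfaces of $X$ of bounded degree. This proves (1).

Suppose $s_1,\dots,s_{i-1}$ chosen. Let $E$ be the space of forms of degree $n_i$, let $V\subset E$ consist of those vanishing on $Z_m$, and let $V'\subset V$ be defined by $J_{i-1}\wedge ds=0$ on $Z_m$. One of $t_1,\dots,t_i$ does not satisfy this equation. Its multiples and Macaulay's bound for the Hilbert function of $Z_m$ give
\[\dim V/V'\geqslant2^{-q}\dim E/V.\]
Since $\ov L$ is nef, $E/V'$ has slope at least $-o(n_i)$. Since $Z_m$ has height zero, every non-zero vector of $E/V$ has Arakelov degree at most $0$, so $E/V$ has slope at most $O(\log n_i)$. Hence $V/V'$ has slope at least $-o(n_i)$, and contains a non-zero vector of degree at least $-o(n_i)$; see \S\ref{app:energy}. Let $s_i$ be a lift of this vector, and $s_{i,v}$ a lift of least norm at $v$.
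\end{proof}

\subsection{Comparison with the Green current}

For an adelic divisor $\ov N$ on $C$, we denote by $g_N$ its Green function at $\infty$.

\begin{defi}\label{nopole}
We say that $Z$ \emph{has no pole} if the following holds for every sequence of effective adelic $\mathbb Q$-divisors $\ov N_m\sim\phi_m^*\ov L+\eta_m$ with $\eta_m\to0$. The functions $\min(1,g_{N_m})$, read on the sceneries, tend to $0$ in $L^1_{\mathrm{loc}}$ in probability.
\end{defi}

\begin{theo}\label{dom}
If $Z$ has no pole, then $S_W\leqslant c\,\pi_0^*T^{k-1}$ for almost every $W$.
\end{theo}

\begin{proof}
We write $s_i$ for the form $s_{i,\infty}$ of Lemma \ref{ci}, scaled to have norm $1$. By Cauchy's inequalities and the continuity of the metric, differentiation multiplies norms by at most $e^{o(n_i)}$ at each place, and by at most $1$ outside a fixed finite set of places. Divide the pointwise norm $|J_i|$ by a factor $e^{o(n_i)}$ so that $|J_i|\leqslant1$. A non-zero coordinate of $J_i|_{Z_m}$ gives, after division by its degree, a divisor $\ov N_m$ as in Definition \ref{nopole}. Hence
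\begin{equation}\label{jac}
|J_i|^{1/n_i}\longrightarrow1\quad\text{in measure on the sceneries}.
\end{equation}

Put $Y_0=X$, and let $Y_i$ be the closure of $Y_{i-1}\cap\{s_i=0,\ J_i\ne0\}$. Then $\deg Y_i\leqslant cn_1\cdots n_i$ and $Z_m\subseteq Y_{k-1}$. Fix a smooth positive $(1,1)$-form $\alpha$ and $\delta>0$. We shall choose small numbers $\varepsilon_i$ and large numbers $A_i$, in the order $\varepsilon_1,A_1,\varepsilon_2,\dots$ Let $|\cdot|_i$ be a smooth metric on $L$, with curvature $\omega_i\geqslant0$, within a factor $e^{\varepsilon_i}$ of the canonical metric. Put
\[\chi_i=\prod_{1\leqslant j\leqslant i}|J_j|^{A_j/n_j},\qquad
\mathcal I_i=\frac1{n_1\cdots n_i}\int_{Y_i}\chi_i\,\alpha\wedge\omega_{i+1}\wedge\dots\wedge\omega_{k-1}.\]
We claim that $\mathcal I_i\leqslant\mathcal I_{i-1}+2\delta+o(1)$.

Write $n=n_i$, $\varepsilon=\varepsilon_i$ and $\eta=e^{-7\varepsilon n}$. The function $\varphi=\frac1{2n}\log(|s_i|_i^2+\eta^2)$ is $O(\varepsilon)$. With $\nabla$ the Chern connection, it satisfies
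\begin{equation}\label{tube}
n(\omega_i+dd^c\varphi)\geqslant\frac{\sqrt{-1}}{2\pi}\,\frac{\eta^2\,\nabla s_i\wedge\ov{\nabla s_i}}{(|s_i|_i^2+\eta^2)^2}.
\end{equation}
Consider a point of $Y_i$ where $|J_i|\geqslant e^{-\varepsilon n}$, and the ball of radius $e^{-3\varepsilon n}$ around it. By the implicit function theorem, $Y_{i-1}$ and $Y_i$ are smooth and asymptotically affine in this ball. The section $s_i$ is asymptotically affine on $Y_{i-1}$, with derivative at least $e^{-2\varepsilon n}$. As $|J_j|\geqslant e^{-o(n)}|J_i|$ for $j<i$, the function $\chi_{i-1}$ is asymptotically constant there. The right side of \eqref{tube} has mass $1-o(1)$ on each normal disc to $Y_i$ in $Y_{i-1}$. So these points contribute to $\mathcal I_i$ at most
\[\frac1{n_1\cdots n_{i-1}}\int_{Y_{i-1}}\chi_{i-1}\,\alpha\wedge(\omega_i+dd^c\varphi)\wedge\omega_{i+1}\wedge\dots\wedge\omega_{k-1}+o(1).\]
The function $\chi_{i-1}$ lies between $0$ and $1$, and is $c'T$-psh with $c'$ depending only on $A_1,\dots,A_{i-1}$. Integration by parts and the Cauchy--Schwarz inequality bound the term in $dd^c\varphi$ by $c''\sqrt\varepsilon$, with $c''$ depending only on $c'$ and $\alpha$. Choose $\varepsilon_i$ to make this less than $\delta$. The other points of $Y_i$ contribute $O(e^{-A_i\varepsilon_i})$, and we choose $A_i$ to make this less than $\delta$. This proves the claim.

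Thus $\int_{Z_m}\chi_{k-1}\alpha\leqslant c\deg Z_m\,(\mathcal I_0+2k\delta+o(1))$. The integral $\mathcal I_0$ is close to $\int_X\alpha\wedge T^{k-1}$ when the $\varepsilon_i$ are small. By \eqref{jac} and \eqref{fatou},
\[I(\Phi_0^*\alpha)\leqslant c\int_X\alpha\wedge T^{k-1}.\]
Finally take $\alpha$ supported in the ball of a box, and apply this to $1_{w_n(B)}(f^n)^*\alpha$. By \eqref{box}, the integral of $\langle S_w,\alpha\rangle$ over the pasts beginning with $w_n$ is at most $cd^{-kn}\int\alpha\wedge T^{k-1}$. The martingale theorem gives $S_w\leqslant cT^{k-1}$, and invariance extends this to all of $W$.
\end{proof}

\subsection{Structure of poles}

\begin{prop}\label{exceptional}
If $Z$ has a pole, there is a proper closed subset $Y\subset X$ with $f^{-1}(Y)=Y$, such that the divisor $\phi_m^*Y$ has degree at least $cD_m$ for infinitely many $m\in\cM$.
\end{prop}

\begin{proof}
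Let $\ov N_m$ violate Definition \ref{nopole}. We have $\int g_{N_m}d\mu_C\leqslant\eta_m$.

\emph{Step 1.} Along a subsequence, $\min(1,g_{N_m})$ converges in law, jointly with the scenery, to a function $g$ on the leaf. It satisfies $0\leqslant g\leqslant1$, $dd^cg\leqslant\tau$ and $\int g\,d\tau=0$, and it is non-zero with positive probability. A non-constant bounded function on $\CC$ is not superharmonic. So with positive probability $dd^cg$ has a positive density $\theta$ at the root with respect to $\tau$.

Read on $F^j\Phi$, the function $d^jg$ is non-negative, and its Laplacian is $\theta\tau+o(1)$ on the unit disc. Hence it does not tend to $0$ in measure near the root, along any subsequence. By \eqref{fatou}, for all large $j$,
\begin{equation}\label{lower}
\liminf\ \bE\,\frac1{D_{m+j}}\int_C\min(1,d^jg_{N_m})\,\phi_{m+j}^*\omega\geqslant c_1>0.
\end{equation}

\emph{Step 2.} Fix $j$, and put $\phi=\phi_{m+j}$, $D=D_{m+j}$ and $\ov N=d^j\ov N_m$. Let $t>0$ be small and $R$ large. Since $\En(tu)=O(t^2)$, formula \eqref{HS} gives a section $s$ of some $nL$ on $X$, depending only on $t$, with the following property. After adding constants to its Green functions, $\ov M=\frac1n\phi^*\widehat{\operatorname{div}}(s)$ is equivalent to $\phi^*\ov L+\epsilon$ with $\epsilon\leqslant ct^2$, its Green functions at $v\ne\infty$ are non-negative, and $g_M\geqslant-tu$. Adding $\sup|u|$ at $\infty$ gives an effective divisor $\ov M{}^+$. Put
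\[\ov Q=\min(\ov N,\ov M{}^+/R),\qquad\ov N{}'=\ov N-\ov Q=\max(0,\ov N-\ov M{}^+/R),\qquad b=\deg Q/D.\]
The divisor $\ov N{}'$ is semipositive, with heights at least $-c/R$. Let $D\mu'$ be its curvature at $\infty$. Since $\ov N{}'\leqslant\ov N$, we have $\ov N{}'\cdot\ov M\leqslant(ct^2+o(1))D$. Formula \eqref{inter} then gives
\[\int g_M\,d\mu'\leqslant c(t^2+1/R)+o(1).\]

The measure $\lambda=\mu'-D^{-1}dd^c\min(g_{N'},1)$ is positive, as it is the normalized curvature for the Green function $\max(g_{N'},1)$. The function $g_{N'}$ vanishes at the points where $N<M/R$, and the other points carry at most $RbD$ of the degree of $M$. Therefore
\[-t\int u\,d\lambda\leqslant\int g_M\,d\lambda\leqslant\int g_M\,d\mu'+Rb.\]
On the other hand $D\lambda=\phi^*T-Q-dd^cg'$, where $g'=g_Q+\min(g_{N'},1)$ lies between $\min(g_N,1)$ and $g_N$. Integrate $u$, and use $dd^cu=\omega-T$ and \eqref{equi}. We obtain
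\[\frac1D\int\min(g_N,1)\,\phi^*\omega\leqslant-\int u\,d\lambda+cb+o(1)\leqslant c\Big(t+\frac1{Rt}+\frac{Rb}t\Big)+o(1).\]
Choosing $t$ and then $R$, we deduce from \eqref{lower} that $\liminf\bE\,b\geqslant c_2>0$ for all large $j$.

\emph{Step 3.} Choose $z\in C(\Qb)$ at random according to $N/D$, and let $N_z$ be its coefficient in $N$. Consider $\vv=\ord_z(\phi^*\,\cdot\,)/N_z$, a point of the Berkovich space of $X$ over the trivially valued field $\Qb$. Take a limit of its law as $m_0\to\infty$, and then a Ces\`aro limit in $j$. The resulting measure $\nu$ is invariant under $\vv\mapsto d^{-1}f_*\vv$. By Step 2 it gives positive mass to $\{\vv(s)>0\}$. For every non-zero section $s'$ of $n'L$ we have $\int\vv(s')\,d\nu\leqslant n'$, so $\nu$ has finite energy.

By homogeneity of the energy, $\En^*(f_*\nu)=d\,\En^*(\nu)$. By Lemma \ref{balanced}, if a subvariety is the centre of $\vv$ with positive probability, then so is every subvariety above it. By invariance these centres are periodic. So the orbit $Y$ of a proper centre is totally invariant. Since $\int\min(1,\vv(I_Y))\,d\nu>0$, the degree of $\phi_m^*Y$ is at least $cD_m$ on a set of positive upper density.
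\end{proof}

Call an effective adelic $\mathbb R$-divisor $\ov G$ on $C$ \emph{admissible} if $\ov G\cdot\ov L=\ov G{}^2=0$. By \S\ref{app:curve}, this means that it has the curvature and the heights of a multiple of $\ov L$. By \eqref{inter}, $g_G$ then vanishes on the support of $\mu_C$.

\begin{prop}\label{admissible}
If $Z$ has a pole, then after enlarging $K$ there is an admissible divisor $\ov N$, with $N=\sum a_iz_i$ of degree one and $a_i>0$, which has the following property. For every non-zero section $s$ of a multiple of $L$ on $X$, the numbers $\ord_{z_i}(\phi_m^*s)/(a_iD_m)$ for different $i$ differ by $o(1)$.
\end{prop}

\begin{proof}
Let $\ov G_m$ be effective divisors supported in a fixed finite set, such that $G_m\to G$ and $c\ov L-\ov G_m+o(1)$ is nef. We claim that they converge to an admissible divisor. Nefness gives $0\leqslant\ov G_m\cdot\ov L\leqslant o(1)$, and then $\ov G{}_m^2\geqslant-o(1)$. Give $G$ the Green functions of mean zero whose curvature is proportional to that of $\ov L$. The first inequality shows that $\ov G\cdot\ov L=0$, and that the means of the Green functions of $\ov G_m$ tend to $0$. The second one and the Hodge index theorem show that $\ov G{}^2=0$, and that the Green functions converge in energy. So $\ov G$ is effective, and the claim follows.

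Apply this to $\ov G_m=d^{-m}\min_l\phi_m^*(\widehat{\operatorname{div}}(s_l)+c)$, where the $s_l$ generate a twist of the ideal of the set $Y$ of Proposition \ref{exceptional}. These divisors are supported on $\phi_0^{-1}(Y)$. So there is a non-zero admissible divisor. Take one, $\ov N$, of degree one and with minimal support.

Let $(b_i)$ be a limit point of $(d^{-m}\ord_{z_i}\phi_m^*s)$. For $\theta>0$, the claim applies to $\min(\ov N,\theta d^{-m}\phi_m^*(\widehat{\operatorname{div}}(s)+c))$. The limit $\ov G\leqslant\ov N$ has coefficients $\min(a_i,\theta b_i)$, and $\ov N-\ov G$ is admissible. If $b_i/a_i$ were not constant, a suitable $\theta$ would contradict minimality.
\end{proof}

\section{Independence of the past}

The purpose of this section is to prove the following result.

\begin{theo}\label{indep}
Either germs are independent of the past, or tangents are independent of the past in a family in which $\Phi_0$ is an immersion.
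\end{theo}

If $\Phi_0$ has a critical point, so has $\Phi_1$. This event is therefore invariant, and every family contains one on which it is constant. By Lemma \ref{ramified}, the theorem follows from Propositions \ref{flat}, \ref{singular} and \ref{polecase}.

\subsection{Flat leaves}

\begin{prop}\label{flat}
If $\tau$ is not almost surely singular, then with positive probability it is a multiple of Lebesgue measure. In any family of such leaves, tangents are independent of the past.
\end{prop}

\begin{proof}
With positive probability $\tau$ has a finite positive density at the root. The measure of $F^n\Phi$ then tends to a multiple of Lebesgue measure, and by recurrence $\tau$ is itself one.

For such leaves $\xi=\Phi_0'(0)$ transforms by $A_x=d^{-1/2}D_xf$. By Lemma \ref{expansion} with $j=k$, the norms of $(A_x^n)^{-1}$ are bounded in probability. So \eqref{martingale} gives $m_{\hat x}=m_x$. The tangent measure is a constant multiple of $\int|\xi|^2\delta_{[\xi]}\,dm_{\hat x}(\xi)\,d\mu_W(\hat x)$, and the assertion follows.
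\end{proof}

\subsection{Singular leaves without pole}

Here we assume that $Z$ has no pole. We work in any family; Theorem \ref{dom} holds for it with a larger constant.

\begin{lemm}\label{flux}
Let $\Theta=aT+dd^c\varphi\geqslant0$, with $a>0$ and $\varphi$ bounded. The density $\rho(\hat x)$ of $\pi_0^*\Theta\wedge S_W$ with respect to $\mu_W$ depends only on $x_0$.
\end{lemm}

\begin{proof}
Choose $\hat x,\hat x'$ independently above the same $\mu$-random point. Fix a box, and a test function $\chi\geqslant0$ on $B$ with $\int\chi\,d\mu=1$. Let $\mathcal B_n$ be the event that $\hat f^n\hat x$ and $\hat f^n\hat x'$ both lie in the box, with pasts $w$ and $w'$; then $w_n=w_n'$. By the martingale theorem, $\mathcal B_n$ is asymptotically the event $\hat f^n\hat x\in B\times\Sigma$, and on it $S_w-S_{w'}\to0$ in probability.

Put $\Theta_n=d^nw_n^*\Theta$. The sets $w_n(B)$ are disjoint and shrink, so differentiation of measures gives, in probability on $\mathcal B_n$,
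\[\int\chi\,\Theta_n\wedge S_w=d^{kn}\int_{w_n(B)}(\chi\circ f^n)\,\Theta\wedge S_{W(\hat x)}=\rho(\hat x)+o(1).\]
The same holds for $\hat x'$. The current $f^n_*\Theta$ has mass $O(d^{(k-1)n})$, so the mass of $\Theta_n$ is bounded in probability. Its local potentials thus stay in a compact family of psh functions. Such a family is also compact in $L^1_{\mathrm{loc}}(T^{k-1}\wedge\omega)$, as $T$ has continuous potentials. By Theorem \ref{dom}, $\int\chi\,\Theta_n\wedge(S_w-S_{w'})\to0$ in probability. Since $\hat\mu$ is mixing, $\rho(\hat x)=\rho(\hat x')$ almost surely.
\end{proof}

Put $\langle\psi,\psi'\rangle=\int d\psi\wedge d^c\psi'\wedge T^{k-1}$.

\begin{lemm}\label{approx}
For every smooth $\psi$ there are uniformly bounded functions $\psi_j$, each psh with respect to some multiple of $T$, such that:
\begin{enumerate}
\item $(\psi_j)$ is a Cauchy sequence for $\langle\cdot,\cdot\rangle$, and $\psi_j\to\psi$ in $L^2(\mu)$;
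\item the part of $dd^c\psi_j\wedge T^{k-1}$ singular to $\mu$ has mass tending to $0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Solve $(T+dd^c\varphi)^k=e^{H}T^k$ with $H=R(\varphi-t\psi)$; see \S\ref{app:energy}. Then $|\varphi|\leqslant t\sup|\psi|$. For fixed $R$ we have $H=O(t)$ and $\int e^Hd\mu=1$, so $\int e^{H/k}d\mu=1+O(t^2)$. Dinew's inequality gives $(T+dd^c\varphi)\wedge T^{k-1}\geqslant e^{H/k}T^k$. Comparing masses, we see that $\psi'=\varphi/t$ satisfies
\[dd^c\psi'\wedge T^{k-1}=\frac Rk(\psi'-\psi)T^k+O(t)\]
in total variation. Multiplying by $\psi'-\psi$ gives
\[\langle\psi',\psi'-\psi\rangle+\frac Rk\int(\psi'-\psi)^2\,T^k=O(t).\]
Let $R\to\infty$ and $t\to0$ fast enough. We get a sequence of bounded energy which tends to $\psi$ in $L^2(\mu)$ and satisfies (2). Suitable convex combinations form a Cauchy sequence.
\end{proof}

\begin{prop}\label{singular}
Assume that $Z$ has no pole and that $\tau$ is almost surely singular. Then germs are independent of the past, or tangents are independent of the past in the given family.
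\end{prop}

\begin{proof}
Let $\psi$ run over a countable dense set of smooth functions. By Theorem \ref{dom}, after passing to subsequences, the $\psi_j$ converge on almost every leaf in $H^1_{\mathrm{loc}}$ and quasi-everywhere. We may also assume that $\psi_j\to\psi$ $\mu$-almost everywhere. Put $\psi_\infty=\limsup\psi_j$, a function on $X$, and
\[\mathcal G=\bigcup_\psi\{\psi_\infty\ne\psi\}.\]
Then $\mu(\mathcal G)=0$.

Suppose first that $\alpha=1_{\mathcal G}\,\Phi_0^*\omega$ is non-zero. On a typical leaf, $\Phi_0^{-1}(\mathcal G)$ is quasi-open, and its complement is non-polar since it carries $\tau$. By Lemma \ref{approx}(2) and Theorem \ref{dom}, the mean of $1_{\mathcal G}|dd^c(\psi_j\circ\Phi_0)|$ tends to $0$. So $\psi_\infty\circ\Phi_0$ is bounded, weakly harmonic on this quasi-open set, and equal to $\psi\circ\Phi_0$ outside. By \cite[Chapter 4]{FOT},
\[\psi_\infty(\Phi_0(t))=\int\psi\circ\Phi_0\,d\varpi_t\]
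quasi-everywhere, where $\varpi_t$ is the exit distribution of Brownian motion from this set. It has no atoms. So (b) of Lemma \ref{criterion} holds, and (a) follows from Theorem \ref{dom}. Germs are independent of the past.

Suppose now that $\alpha=0$. Identify an open subset of $W$ with its image in $X$, and let $\chi$ be a test function on it. Then
\[\int\psi\,dd^c\chi\wedge S_W=\lim_j\int\chi\,dd^c\psi_j\wedge S_W.\]
On the right, the singular part tends to $0$. The absolutely continuous part is the same for all such identifications, by Lemma \ref{flux}. Since the forms $\psi\,dd^c\chi$ span a dense set of test forms, so is $S_W$.

It remains to see that the tangent line of a leaf is a function of the point. The measures $d^{-n}\Phi_n^*\omega$ converge to the singular measure $\tau$, so $d^{-n/2}|\Phi_n'|\to0$ in Lebesgue measure. By Lemma \ref{expansion} with $j=k-1$ and Theorem \ref{dom}, the second smallest singular value of $d^{-n/2}Df^n$ at $\Phi_0(t)$ is bounded below in probability. So the tangent line is the limit in measure of the least expanded direction of $Df^n$ at $\Phi_0(t)$.
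\end{proof}

\subsection{Leaves with a pole}\label{sec:withpole}

\begin{prop}\label{polecase}
If $Z$ has a pole, germs are independent of the past.
\end{prop}

\begin{proof}
Let $\ov N$ be given by Proposition \ref{admissible}. Put $g_m=D_mg_N$ and $\vv_m=\ord_{z_1}(\phi_m^*\,\cdot\,)/(a_1D_m)$. Off the poles, $dd^cg_m=\phi_m^*T$. By Harnack's inequality we may assume that $g_m$, read on the sceneries, converges to a continuous function $g\geqslant0$ on the leaf. It satisfies $dd^cg=\tau$ and vanishes on the support of $\tau$.

Regard the law of the scenery at time $m$, together with $(\vv_{m+j})_{j\in\mathbb Z}$, as a random function of $m$, and pass to the limit. This writes $\bP$ as a shift-invariant average of laws, each obtained along a sequence of $m\in\cM$ on which every $\vv_{m+j}$ converges. Fix one of these laws, and put $\vv=\lim\vv_m$. We have $\vv(s)\leqslant n$ for non-zero $s\in H^0(X,nL)$. Let $\ov\vv$ be the limit of the mean of $\vv/n$ over a basis of $H^0(X,nL)$ adapted to the filtration by $\vv$.

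For $A>0$ put $\alpha_A=dd^c\max(g,A)$. Let $\varpi_t$ be the harmonic measure of $\{g>0\}$. As $\min(g,A)$ is the Green potential of $\alpha_A$, we have $\int\varpi_t\,d\alpha_A(t)=\tau$. So $I(\alpha_A)=1$. The probability measure $\lambda_A$ on $X$ defined by $\int\varphi\,d\lambda_A=I((\varphi\circ\Phi_0)\alpha_A)$ is therefore, by \eqref{fatou}, the limit of the images of $D_m^{-1}(\phi_m^*T-dd^c\min(g_m,A))$.

\emph{Step 1: $\En^*(\lambda_A)\leqslant A\ov\vv$.} Let $s\in H^0(X,nL)$ be non-zero and defined over $K$. The effective divisor $D_m\ov N$ has the same heights as $\phi_m^*\ov L$. So by \eqref{inter}, the sum of $g_m$ over the zeros of $\phi_m^*s$ other than the $z_i$ is at most $\sum_v\int\log|s|_v\,c_1(\phi_m^*\ov L)_v$. The zeros at the $z_i$ number $(\vv(s)+o(1))D_m$. The Poincar\'e--Lelong formula gives
\[\int\log|s|\,d\lambda_A+\sum_{v\ne\infty}\log\|s\|_v\geqslant-A\vv(s).\]
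Average this over the basis in \eqref{HS}. We get $\int\varphi\,d\lambda_A\geqslant\En(\varphi)-A\ov\vv$ for every continuous $T$-psh function $\varphi$.

\emph{Step 2.} Let $\varphi$ be continuous and $T$-psh. Extend the filtration by $\vv$ to complex sections, and put
\[\varphi_n=\sup\Big\{\frac1n\big(\log|s|+A\vv(s)\big)\ :\ s\in H^0(X,nL)_\CC,\ |s|\leqslant e^{n\varphi}\Big\}.\]
These functions are continuous, $T$-psh and at most $\varphi+A$, and they increase along the powers of $2$. Take a basis $(e_i)$ which is adapted to the filtration and orthonormal for the John ellipsoid of the unit ball of $n\varphi$. The unit ball of any continuous weight above $\sup_n\varphi_n$ contains all the $e^{A\vv(e_i)}e_i$. The volume formula of \S\ref{app:energy}, and the continuity of $\En$ along monotone sequences, give
\begin{equation}\label{ray}
\lim\En(\varphi_n)\geqslant\En(\varphi)+A\ov\vv.
\end{equation}

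By the maximum principle on $\{g_m>0\}$ and Proposition \ref{admissible}, the function $\log|s\circ\Phi_0|+\vv(s)g$ is bounded above on the leaf. It is subharmonic on $\{g>0\}$. Therefore
\begin{equation}\label{schwarz}
\varphi_n(\Phi_0(t))\leqslant\int\varphi\circ\Phi_0\,d\varpi_t\qquad\text{when }g(t)=A.
\end{equation}
Taking $\varphi=0$ gives $\En^*(\lambda_A)=A\ov\vv$.

In general, the right side of \eqref{schwarz} has $\alpha_A$-mean $\int\varphi\,d\mu$. By Step 1 and \eqref{ray}, the left side has mean at least $\En(\varphi)-o(1)$. Replace $\varphi$ by $\varepsilon\varphi$: the two means differ by $O(\varepsilon^2)+o(1)$. So $\int\varphi\circ\Phi_0\,d\varpi_t$ is an $L^1$-limit of functions of $\Phi_0(t)$. Differences of such $\varphi$ are dense in the continuous functions, so (b) of Lemma \ref{criterion} holds for $\alpha_A$.

\emph{Step 3.} Denote by a prime the objects attached to the shifted law. Then $f_*\lambda_A=\lambda'_{dA}$. Step 2 and Lemma \ref{balanced} give $\ov\vv{}'\leqslant\ov\vv$. By shift invariance, equality holds for almost every law and all its shifts. Lemma \ref{balanced} now shows that for $t$ chosen according to $\alpha_A$, the point $\Phi_{-n}(t)$ is uniformly distributed among the preimages of $\Phi_0(t)$. By \eqref{box}, the image of $\int\alpha_A\,d\nu_W$ is absolutely continuous with respect to $\lambda_A$. This is (a), and Lemma \ref{criterion} applies.
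\end{proof}

\section{Uniformization}

In this section, $\cA$ denotes the invariant event provided by Theorem \ref{indep}, and $U=\pi_0(W)$ is the Zariski open set of Lemma \ref{image}. Subvarieties are defined over $\Qb$.

\subsection{Absence of first integrals}

\begin{lemm}\label{factor}
Let $p:X'\to X$ be a finite cover with $X'$ normal, and $f'$ a lift of an iterate $f^a$. Let $\pi:X'\dashrightarrow Y$ be a dominant map to a projective variety of positive dimension, with $\pi f'=f_Y\pi$ for an endomorphism $f_Y$. Then $f_Y$ is polarized; let $T_Y$ be its Green current. On every curve $Z'$ above $Z_m$, with $m\in\cM$ large,
\[\hat h_{f_Y}\circ\pi=c'\,\hat h_f\circ p\quad\text{and}\quad\pi^*T_Y=c'\,p^*T,\]
where $c'$ belongs to a fixed finite set of positive numbers.
\end{lemm}

\begin{proof}
By \cite[Theorem 1.3]{MZ}, $f_Y$ is polarized, with the same multiplier $d^a$. Let $\ov L_Y$ be the canonically metrized polarization. On the graph of $\pi$, the bundle $cp^*L-\pi^*L_Y$ has a non-zero section. So $\pi^*\ov L_Y\cdot p^*\ov L\cdot(f'^n)_*Z'$ is $O(d^{an})$ for infinitely many $n$. This number is non-negative and proportional to $d^{2an}$, so it vanishes. The Hodge index theorem gives the two equalities with some $c'\geqslant0$.

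If $c'=0$, then $\pi(Z')$ is a point of height zero. It is preperiodic, which contradicts the density of the orbit. The constant $c'$ is unchanged when $Z'$ is replaced by a forward image. As at most $\deg p$ curves lie above each $Z_m$, it takes at most $a\deg p$ values.
\end{proof}

\begin{prop}\label{nointegral}
\begin{enumerate}
\item Almost surely, $\Phi_0(\CC)$ lies in no complex algebraic curve.
\item Every prime divisor $H$ of $U$ is met by $\Phi_0$ with positive probability in $\cA$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X'$ and $f'$ be as above, and let $\pi:X'\dashrightarrow Y$ be defined by a non-constant subfield of $\Qb(X')$ stable under $f'^*$. We first show that no local lift to $X'$ of a typical leaf near its root lies in a fibre of $\pi$.

We may assume that the general fibre is irreducible. Take for $Y$ the normalized closure of the set of fibres in the Chow variety. The direct image of cycles then makes $f_Y$ a morphism \cite[Theorem 4.19]{Na}. A lift $\Psi$ of the leaf is a limit of discs in curves $Z'$. So Lemma \ref{factor} gives $(\pi\Psi)^*T_Y\geqslant c\tau\ne0$ near the root, and $\pi\Psi$ is not constant.

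(1) Suppose that with positive probability $\Phi_0(\CC)$ lies in an irreducible curve. The $\Qb$-closure $Y$ of its Chow point takes countably many values, and determines the one attached to $F\Phi$. So it is periodic, say of period $a$. Thus $f^{an}$ has degree $d^{an}$ on the general member of $Y$. A general member through a general point $x$ contains $d^{an}$ points of the finite set $f^{-an}(f^{an}(x))$. By B\'ezout's theorem there are only finitely many such members. So the universal curve over $Y$ is generically finite over $X$. It is dominant because the root is $\Qb$-generic. The normalization $X'$ of $X$ in its function field contradicts the first paragraph.

(2) Suppose that almost all leaves in $\cA$ avoid infinitely many prime divisors. They also avoid the singular locus, by Proposition \ref{transv}. Remove enough of these divisors from $X_{\mathrm{reg}}$ that the quasi-Albanese variety $G$ has dimension greater than $k$. The closure $Y$ of the image is not a translate of a subgroup. By \cite{No}, the Zariski closure in $G$ of a leaf is a translate of a semi-abelian subvariety. It passes through a $\Qb$-generic point of $Y$, so this subgroup stabilizes $Y$.

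Hence the field of functions in $\Qb(X)$ that are constant on almost every leaf of $\cA$ is larger than $\Qb$. It is stable under $f^*$, which is again a contradiction. So the avoided divisors are finite in number. By stationarity their union is stable under $f^{-1}$, and it is disjoint from $U$ by Lemma \ref{image}.
\end{proof}

\subsection{Ramification of the iterates}

\begin{lemm}\label{covering}
Almost surely $h_0:\CC\to\Lambda_0$ is a universal covering.
\end{lemm}

\begin{proof}
By Proposition \ref{nointegral}(1), each $\Lambda_n$ is $\CC$ or $\CC^*$ and has infinite $T$-mass; finite mass would give finite area, hence an algebraic curve. The map $\Lambda_0\to\Lambda_1$ has finitely many critical points. Suppose that it has some with positive probability. Let $\Lambda^a$ be their neighbourhood of $T$-mass $a$ for a complete flat metric, and let $\alpha$ be the restriction of $\tau$ to $h_0^{-1}(\Lambda^a)$. This measure is equivariant, and $I(\alpha)>0$ for large $a$.

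Put $N_\alpha(R)=\int_0^R\alpha(\DD(r))\,dr/r$. By the first main theorem of Nevanlinna theory, $N_\alpha$ is $a$ times the characteristic function of $h_0$, up to $O(1)$. This holds for every $a$, so $N_\alpha=o(N_\tau)$. For fixed $R$, the law of $d^{-n}N_\tau(Rr_{-n})$ does not depend on $n$. Hence $d^{-n}\alpha(\DD(Rr_{-n}))\to0$ in probability. As $\alpha\leqslant\tau$, formula \eqref{mean} gives $I(\alpha)=0$, a contradiction.

So all the maps $\Lambda_{-n}\to\Lambda_0$ are coverings. By Proposition \ref{poly}, $h_{-n}$ is injective on any given disc for large $n$. Thus $h_0$ lifts to an injective map from $\CC$ to the universal cover $\CC$, which is an isomorphism.
\end{proof}

For a prime divisor $H$, let $e(H)$ be the supremum of the ramification indices of all iterates of $f$ above $H$. Let $e_f(H)$ be the ramification index of $f$ along $H$.

\begin{prop}\label{orbifold}
For every prime divisor $H$ of $U$, the number $e(H)$ is finite, and $e(H)=e_f(H')e(H')$ for every component $H'$ of $f^{-1}(H)$. Moreover $e(H)=1$ for all but finitely many $H$.
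\end{prop}

\begin{proof}
By Proposition \ref{nointegral}(2), leaves in $\cA$ meet $H$. By Proposition \ref{transv}, they do so at $\Qb$-generic points of $H$.

Suppose that germs are independent of the past, and let $\Phi_0$ meet $H$ at $t$ to order $e$. Each of the $d^{kn}$ preimages of $\Phi_0(0)$ is $\Phi'_{-n}(0)$ for a typical leaf $\Phi'$ with the same germ. By Lemma \ref{covering}, $\Phi_0'=\Phi_0$ after a linear reparametrization. So all local lifts of $\Phi_0$ by $f^n$ are entire, and one of them passes at $t$ through any given preimage of $\Phi_0(t)$. Hence every ramification index above $H$ divides $e$. By Proposition \ref{transv}, $\Phi_{-n}$ is transversal to $f^{-n}(H)$ at $t$ for large $n$, so $e=e(H)$. Applying this to $\Phi_{-1}'$ gives the formula.

Suppose now that tangents are independent of the past and that the leaves are immersions. Choose a typical $W$, and a point $y\in W$ above a $\Qb$-generic point $b\in H$, such that in every neighbourhood of $y$ a positive measure of curves crosses $\pi_0^{-1}(H)$. Let $y'$ be any point above $b$ in any typical $W'$. Let $e,e'$ be the ramification indices of $\pi_0$ at $y,y'$. We claim that $e=e'$.

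Let $x$ be a local equation of $H$. For a unit tangent vector $\xi$, put $\vartheta=\log|dx(\xi)|/\log|x|$. Along a curve of $W$ approaching $H$ near $y$, we have $\vartheta\to1-1/e$, because the curve is transversal in $W$ and immersed in $X$. In $W'$ the limit is $1-1/e'$. Consider on the curves the measure $\varepsilon^{-2}1_{\{|x|<\varepsilon\}}|dx|^2$, restricted to the set where $\vartheta$ is close to $1-1/e$. Its total mass near $y$ stays bounded below as $\varepsilon\to0$.

If $e\ne e'$, its mass near $y'$ tends to $0$ on each curve. It is also uniformly bounded: on a compact set, the number of isolated intersections of a curve of bounded degree with a level set of $x\circ\pi_0$ is bounded, by Gabrielov's theorem. So the total mass tends to $0$. This contradicts the equality of the tangent measures, and proves the claim.

Every $b'\in f^{-n}(b)$ lies in $U$, so $b'=\pi_0(y'')$ for some $y''\in W$. The claim for $y'=\hat f^n(y'')$ shows that $e$ is the product of the indices of $f^n$ at $b'$ and of $\pi_0$ at $y''$. Since $\pi_{-n}$ is \'etale at any given point for large $n$, we get $e=e(H)$, and likewise $e/e_f(H')=e(H')$.

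Finally, $e(H)>1$ exactly when $H$ is a forward image of a component of the ramification divisor. Suppose that such a component $R$ has an infinite orbit, and let $H=f^j(R)$. There is a constant $c$ such that, for $n=j-c$, the map $f^n$ is unramified above $H$. Each component of $f^{-n}(H)$ then has $e>1$. So it is the image of a component of the ramification divisor under one of the first $2c$ iterates. The degree of $(f^n)^*H$ is therefore bounded. But it equals $d^n\deg H$, which is absurd for large $j$.
\end{proof}

\subsection{The covering group}

\begin{theo}\label{unif}
The map $\pi_0:W\to U$ is a ramified Galois covering whose group $\Gamma$ is finitely generated and virtually nilpotent. The map $f$ lifts to an automorphism $\tilde f$ of $W$, and $\tilde f\,\Gamma\tilde f^{-1}$ has index $d^k$ in $\Gamma$.
\end{theo}

\begin{proof}
For $y\in W$, the points $\pi_{-n}(y)$ lie infinitely often outside the finitely many divisors with $e>1$. By Proposition \ref{orbifold}, $\pi_0$ has index exactly $e(H)$ along every component of $\pi_0^{-1}(H)$. So the normalized pull-back of $f^n$ to $W$ is unramified in codimension one. It is \'etale by purity, and trivial since $W\simeq\CC^k$.

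Let $y\in W$ and $y'\in W'$ lie above the same $\Qb$-generic point. There are compatible lifts $\gamma_n:W\to X$ of $\pi_0$ by $f^n$ with $\gamma_n(y)=\pi_{-n}(y')$. They satisfy $\gamma_n^*T=d^{-n}\pi_0^*T$, so they form a normal family by Lemma \ref{brody}. They shrink a neighbourhood of $y$, hence every compact set. By recurrence to a box, $(\gamma_n)_n$ defines a map $W\to W'$ over $X$ sending $y$ to $y'$. By symmetry it is an isomorphism.

Taking $W'=W$ shows that $\pi_0$ is Galois. Comparing $\hat fW$ with $W$ gives $\tilde f$, and the index is the degree of $f$. The group $\Gamma$ is a quotient of the fundamental group of a Zariski open set, so it has a finite symmetric set of generators.

Let $\hat x\in W$ be typical. For a set of $n$ of positive density, $\pi_{-n}$ maps a neighbourhood $W_n$ of $\hat x$ isomorphically onto the ball $B$ of a fixed box, with $x_{-n}\in\frac12B$. For $\gamma\in\Gamma$, the map $\pi_{-n}\gamma\,\pi_{-n}^{-1}:B\to X$ pulls $T$ back to $T$. By Lemma \ref{brody}, all these maps are uniformly Lipschitz on $\frac34B$.

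Join $\hat x$ by paths to its images under the generators. Every $\Gamma$-translate of these paths then has length at most $ce^{-\delta n}$ after projection by $\pi_{-n}$, for some $\delta>0$. So every word of length less than $c'e^{\delta n}$ sends $\hat x$ into $W_n$. But $W_n$ contains at most $d^{kn}$ points of the free orbit $\Gamma\hat x$. Hence $\Gamma$ has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{Gr}.
\end{proof}

\section{Bogomolov's conjecture for curves}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma'$ be the intersection of all subgroups of $\Gamma$ of index at most a large integer. It is torsion-free, nilpotent, of finite index, and stable under every endomorphism of $\Gamma$. So $U'=W/\Gamma'$ is a smooth finite cover of $U$, and $\tilde f$ induces an \'etale endomorphism $f'$ of $U'$. Let $X'$ be the normalization of $X$ in this cover. The branch locus is defined over $\Qb$, hence so are $X'$ and $f'$. The map $f'$ extends to a polarized endomorphism of $X'$. Let $Z'$ be a curve above $Z_m$, with $m\in\cM$ large. This proves (1).

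We show that the Albanese variety $A$ of a resolution of $X'$ is non-zero. Otherwise $H^1(U',\mathbb Q)=\operatorname{Hom}(\Gamma',\mathbb Q)$ is spanned by the units of $U'$. After iteration, $f'^*H=dH$ for every prime divisor $H$ outside $U'$, by a comparison of degrees. So $f'^*x$ is a constant multiple of $x^d$ for every unit $x$.

The group $\Gamma'$ is non-trivial. If its first Betti number were $1$, it would be $\mathbb Z$, and the index $d^k$ would equal $d$. As $k\geqslant2$, there are two multiplicatively independent units $x_1,x_2$, which we normalize so that $f'^*x_i=x_i^d$. They send small points of $Z'$ to points of small Weil height. By the toric Bogomolov theorem \cite{Zh92}, a non-constant monomial in $x_1,x_2$ equals a root of unity on $Z'$. It then takes finitely many values on the orbit of $Z'$, which is dense. This is a contradiction.

By \cite[Corollary 1.4]{MZ}, the Albanese map $\alpha$ is dominant, and $f'$ descends to a polarized endomorphism of $A$. With a fixed point as origin, its canonical height is a N\'eron--Tate height. By Lemma \ref{factor}, the pull-back of this height to $Z'$ is a positive multiple of $\hat h_f\circ p$. So $\alpha(Z')$ is a curve containing a small sequence. By \cite{Ul,Zh98} it is a torsion translate of an elliptic curve.
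\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A preperiodic curve contains infinitely many preperiodic points \cite{Fa}. Suppose that $Z$ is not preperiodic. The points of $Z'$ above the torsion points of $\alpha(Z')$ have height zero, which proves the first assertion. By Lemma \ref{factor}, $T|_{Z'}$ is the pull-back of a flat form, so $\mu_C$ has full support. The embedding $\Qb\subset\CC$ was arbitrary.

In case (1), $\mu_C$ vanishes on the open set of normality. In case (2), $\ov L$ is represented by the hyperplane at infinity with its non-negative escape-rate functions. Since $\ov L{}^2=0$ on $C$, formula \eqref{inter} shows that $\mu_C$ is supported in the filled Julia set, which is bounded. Both conclusions contradict full support.
\end{proof}

\appendix
\section{Heights, energy and equilibrium measure}

This appendix states the known results used above, together with four lemmas adapted to a possibly singular $X$.

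\subsection{Adelic divisors on a curve}\label{app:curve}

An adelic $\mathbb R$-divisor $\ov G$ on $C$ is \emph{effective} if $G$ and all its Green functions are non-negative. It is \emph{nef} if it is semipositive with non-negative heights. The notation $\ov G+\eta$ means that constants with weighted sum $\eta$ are added to the Green functions. One has
\begin{equation}\label{inter}
\ov G\cdot\ov G{}'=h_{\ov G}(G')+\sum_v\int g_{G',v}\,c_1(\ov G)_v.
\end{equation}
A nef divisor has non-negative intersection with nef and with effective divisors. The maximum of two semipositive divisors is semipositive, and its height at a point is at least the smaller of their heights.

Assume that $\ov L{}^2=0$ and $\ov G\cdot\ov L=0$. The Hodge index theorem \cite{YZ} says that $\ov G{}^2\leqslant0$, with equality exactly when $\ov G$ has the curvature and the heights of a multiple of $\ov L$. If the curvature of $\ov G$ is proportional to that of $\ov L$, then adding functions of mean zero to its Green functions lowers $\ov G{}^2$ by the sum of their Dirichlet energies.

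\subsection{Slopes and energy}\label{app:energy}

For adelic vector bundles of rank $r$ over $K$, the degree is additive in exact sequences up to $O(r\log2r)$. There is a non-zero vector whose degree is at least the slope minus $O(\log2r)$. We refer to \cite{CM1}. Since $\ov L$ is nef \cite[Appendix A]{CM3} and $L$ is ample, the minimal slope of $H^0(\PP^q,nL)$ is at least $-o(n)$ \cite{Zh95,CM2}.

For a bounded $T$-psh function $\varphi$ on $X$, let
\[\En(\varphi)=\frac1{(k+1)\deg X}\sum_{j=0}^k\int\varphi\,(T+dd^c\varphi)^j\wedge T^{k-j}.\]
Thus $\En(t\varphi)=t\int\varphi\,d\mu+O(t^2)$. If $\varphi$ is continuous, use the norm $\sup|s|e^{-n\varphi}$ at $\infty$. The arithmetic Hilbert--Samuel formula and Minkowski's second theorem give $K$-bases $(s_i)$ of $H^0(X,nL)$ with
\begin{equation}\label{HS}
-\frac1{n\dim H^0(X,nL)}\sum_i\sum_v\log\|s_i\|_v\longrightarrow\En(\varphi).
\end{equation}
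For two continuous weights, the logarithm of the volume ratio of their unit balls, divided by $2n\dim H^0(X,nL)$, tends to the difference of the energies of their psh envelopes \cite{BB}.

For continuous $\psi$ and $R>0$, the equation $(T+dd^c\varphi)^k=e^{R(\varphi-\psi)}T^k$ has a $T$-psh solution, and $|\varphi|\leqslant\sup|\psi|$ by the comparison principle \cite{BEGZ,BBGZ}. If $(T+dd^c\varphi)^k=e^HT^k$ with $\varphi$ bounded, then $(T+dd^c\varphi)\wedge T^{k-1}\geqslant e^{H/k}T^k$ \cite{Di}. These results are applied on a resolution of $X$.

The energy of a probability measure is $\En^*(\lambda)=\sup(\En(\varphi)-\int\varphi\,d\lambda)$, taken over continuous psh $\varphi$. If it is finite, the normalized Monge--Amp\`ere measures of any maximizing sequence converge to $\lambda$ \cite{BBGZ}. The same holds on the Berkovich space of $X$ over a trivially valued field \cite[\S9]{BJ}. There $\En^*$ is homogeneous of degree one under the scaling of valuations.

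\begin{lemm}\label{balanced}
In both settings, $\En^*(f_*\lambda)\leqslant d\,\En^*(\lambda)$. If the two sides are finite and equal, then $\lambda$ is the image of a Galois-invariant measure on the Galois closure of $f$. In the complex case this means that $\lambda=d^{-k}f^*f_*\lambda$.
\end{lemm}

\begin{proof}
The inequality follows from $\En(d^{-1}\varphi\circ f)=d^{-1}\En(\varphi)$. In the case of equality, if $\varphi_j$ is maximizing for $f_*\lambda$, then $d^{-1}\varphi_j\circ f$ is maximizing for $\lambda$. Its Monge--Amp\`ere measures are images of Galois-invariant measures, and so is their limit.
\end{proof}

\subsection{The equilibrium measure}\label{app:dyn}

The measure $\mu$ satisfies $f^*\mu=d^k\mu$. It is mixing, integrates quasi-psh functions and has positive Lyapunov exponents \cite{Gu}. Let $\hat X$ be the space of orbits $\hat x=(x_n)_{n\in\mathbb Z}$, with projections $\pi_n$, shift $\hat f$, and invariant lift $\hat\mu$ of $\mu$.

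A \emph{box} $B\times\Sigma\subset\hat X$ consists of a coordinate ball $B\subset X_{\mathrm{reg}}$ and a measurable set $\Sigma$ of compatible sequences $w=(w_n)$ of inverse branches of $f^n$ on $B$ which contract at a uniform exponential rate. On a box, $\hat\mu=\mu\otimes\kappa$, where $\kappa$ is the restriction of the measure giving weight $d^{-kn}$ to each branch of $f^n$. Countably many boxes of positive measure cover almost all of $\hat X$.

For typical $\hat x$, consider the slices $\hat f^n(B\times\{w\})$ through $\hat x$, at the times when $\hat f^{-n}\hat x\in\frac12B\times\Sigma$. They exhaust a complex manifold $W=W(\hat x)$, the \emph{unstable manifold}. For large $n$, the map $\pi_{-n}$ embeds any given compact subset of $W$, with exponentially small image.

By \cite[Theorem 1.3]{BDM}, the inverse branches along $\hat x$ are conjugate, through slowly varying charts, to resonant polynomial maps. This gives a biholomorphism $\zeta:W\to\CC^k$ with the following property, for a fixed small $\varepsilon>0$ and all large $n$. A neighbourhood $\Omega_n$ of $\hat x$ is mapped isomorphically by $\pi_{-n}$ onto the ball of radius $e^{-\varepsilon n}$ around $x_{-n}$, and $|\zeta|\leqslant e^{cn}$ on $\Omega_n$.

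\begin{lemm}\label{brody}
A non-constant entire curve has $T$-mass at least $1$. A sequence of holomorphic maps $h_n$ to $X$ is normal in each of the following cases: the source is a disc and $h_n^*T$ converges to a measure without atoms; the source is a manifold and $h_n^*T=c_n\Theta$, where $c_n\leqslant1$ and $\Theta$ has continuous potentials.
\end{lemm}

\begin{proof}
Since $u$ is bounded, an entire curve of finite $T$-mass has the same finite area. It is then rational, and this mass is its degree. In both cases, a failure of normality would give, by Brody--Zalcman rescaling, a non-constant entire curve of mass zero.
\end{proof}

\begin{lemm}\label{expansion}
Let $\sigma_1\geqslant\dots\geqslant\sigma_k$ be the singular values of $Df^n$. For $1\leqslant j\leqslant k$, the integral $\int\log(1+d^n\sigma_j^{-2})\,T^j\wedge\omega^{k-j}$ is bounded independently of $n$.
\end{lemm}

\begin{proof}
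Put $\omega'=d^{-n}(f^n)^*\omega$ and $a_j=\omega'^j\wedge\omega^{k-j}$. Then $d^n\sigma_j^{-2}$ is comparable to $a_{j-1}/a_j$. Fix a non-zero homomorphism from $\Omega^k_X$ to a multiple of $L$. Up to a common factor, $a_{j-1}$ and $a_j$ are then comparable to sums $A_{j-1}$ and $A_j$ of squared norms of Jacobian determinants. These are sections of a bundle with curvature $c(\omega+d^n\omega')$.

The function $H_\varepsilon=\log\frac{A_j+A_{j-1}+\varepsilon}{A_j+\varepsilon}$ satisfies $\int H_\varepsilon\,a_j\leqslant c\int a_{j-1}=c\deg X$. The form $dd^cH_\varepsilon$ is a difference of closed positive forms of mass $O(d^n)$. As $\omega'-T=d^{-n}dd^c(u\circ f^n)$, integration by parts shows that replacing $\omega'^j$ by $T^j$ changes the integral by $O(1)$. Let $\varepsilon\to0$.
\end{proof}

\begin{lemm}\label{image}
For almost every $W$, the set $\pi_0(W)$ is one and the same totally invariant Zariski open set $U$. It is disjoint from every proper Zariski closed set $Y$ with $f^{-1}(Y)\subseteq Y$.
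\end{lemm}

\begin{proof}
A backward orbit in $W$ returns to the complement of $Y$, so it cannot start in $Y$.

We follow the argument of \cite{BD}. Let $U_l\subset X_{\mathrm{reg}}$ be the open set over which $f^l$ is \'etale. Join $x\in U_l$ to a general point with equidistributed preimages, by a disc lying in an algebraic curve and relatively compact in $U_l$. The preimage of this curve under $f^n$ has degree $O(d^{(k-1)n})$. By B\'ezout's theorem, all but a proportion $O(d^{-l})$ of the branches of $f^{-n}$ are defined on the disc. By the area--diameter inequality, most of them have small diameter.

So, given a box and $l$ large, we have $x\in f^n(B)$ for all large $n$, and $x\in\pi_0(W)$. By invariance, $\pi_0(W)$ contains the Zariski open set $U=\bigcup_nf^n(U_l)$. Its complement $Y$ satisfies $f^{-1}(Y)\subseteq Y$, with equality by Noetherianity.
\end{proof}

\end{document}
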